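\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\def\Q{\mathbf Q}\def\Z{\mathbf Z}\def\F{\mathbf F}
\def\Qb{\overline{\Q}_p}\def\Fb{\overline{\F}_p}
\def\sbar{\overline s}\def\rhobar{\overline\rho}\def\mubar{\overline\mu}
\def\Rb{\overline R}\def\eb{\overline e}\def\Rl{R^{\mathrm{loc}}}
\def\cO{\mathcal O}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cG{\mathcal G}\def\cH{\mathcal H}\def\cC{\mathcal C}\def\cD{\mathcal D}
\def\m{\mathfrak m}\def\h{\mathfrak h}\def\gl{\mathfrak{gl}}\def\fsl{\mathfrak{sl}}
\def\eps{\varepsilon}\def\hot{\mathbin{\widehat\otimes}}\def\BdR{B_{\mathrm{dR}}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Ind}{Ind}
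\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\len}{length}

\begin{document}
\title[Compatible systems on arbitrary components]{Compatible systems on
arbitrary components of local deformation rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime and let $n\ge2$. We show that an odd polarizable
$n$-dimensional mod $p$ Galois representation of a CM field $F$ has lifts,
belonging to compatible systems, on any prescribed components of its local
deformation rings. At $p$, every regular potentially semistable component is
allowed. We do not assume adequacy: the main hypothesis is irreducibility over
$F(\zeta_p)$. We deduce that all regular components with a global multiplier
are globally realizable, as expected by Calegari, Emerton and Gee.
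\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Our results}
This paper concerns a local-to-global principle for lifts of mod $p$ Galois
representations. One chooses a component of a local deformation ring at each
of finitely many places, and asks for a global lift which lies on these
components, is unramified elsewhere, and belongs to a compatible system.
Calegari, Emerton and Gee \cite[Thm.~4.2.11]{CEG} construct such lifts when the
dimension $n$ is $2$ or odd, $p>2(n+1)$, and each component chosen above $p$ is
\emph{globally realizable}, that is, already known to occur in some compatible
system. We remove the first and third hypotheses, and we remove the second
unless $F\subset F^+(\zeta_p)$.

Here $F$ is an imaginary CM field and $F^+$ is its maximal totally real
subfield. Let $(\sbar,\mubar)$ be an odd polarized representation, with
$\sbar:G_F\to\GL_n(\Fb)$. We call it \emph{acceptable} if
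\begin{itemize}
\item $p$ is odd and $\zeta_p\notin F$;
\item $\sbar(G_{F(\zeta_p)})$ is irreducible; and
\item if $p\mid n$, then $\sbar(G_{F(\zeta_p)})$ has no quotient of order $p$.
\end{itemize}
The reasonable representations of \cite{CEG} are the acceptable ones with
$p>2(n+1)$. For a local component $C$, let $e(C)\ge1$ be the Hilbert--Samuel
multiplicity of the special fibre of its closure in the lifting ring.

\begin{ithm}\label{A}
Let $(\sbar,\mubar)$ be acceptable, of any dimension $n\ge2$, with prolongation
$\rhobar:G_{F^+}\to\cG_n(\Fb)$. If $F\subset F^+(\zeta_p)$, assume also that
$p>2(n+1)$ or that $(\sbar,\mubar)$ is automorphic. Let $\mu$ be a de Rham lift
of $\mubar$. Let $S$ be a finite set of finite places of $F^+$ containing those
above $p$ and those at which $\rhobar$ or $\mu$ ramifies. For each $v\in S$ let
$C_v$ be any $\mu$-polarized component for $\rhobar|_{G_{F^+_v}}$, regular if
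$v\mid p$.

Consider the $\mu$-polarized deformations of $\rhobar$ to $\overline\Z_p$ which
are unramified outside $S$ and lie on $C_v$ for every $v\in S$.
\begin{enumerate}
\item There are finitely many of them, and at least $\prod_{v\in S}e(C_v)$.
In particular, there is at least one.
\item Each of them is potentially automorphic, and belongs to an odd, regular,
polarized, weakly irreducible compatible system.
\item If $(\sbar,\mubar)$ is automorphic, then each of them is automorphic.
\end{enumerate}
\end{ithm}

The places of $S$ need not split in $F$. As a consequence we settle the
expectation stated in \cite[\S1.1]{CEG}. The bound on $p$ in the next statement
is part of the definition of global realizability.

\begin{ithm}\label{B}
Let $p>2(n+1)$, let $K/\Q_p$ be finite, and let $C$ be a $\mu_K$-polarized
component for a representation $G_K\to\cG_n(\Fb)$. Then $C$ is globally
realizable if and only if it is regular and $\mu_K$ is an integer power of the
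cyclotomic character times a character of finite order.
\end{ithm}

Following \cite[\S1]{EGPZ}, one may hope that lifts exist under the sole
condition which makes the usual dimension bound valid, namely
$H^0(G_{F^+},\ad\rhobar(1))=0$. We do not prove this. In particular we do not
treat $p=2$, or representations which are reducible over $F(\zeta_p)$.

\subsection{History and motivation}
For modular forms of weight two, with conditions away from $p$, the problem was
solved by Diamond and Taylor \cite{DT}. The method used since is that of Khare
and Wintenberger \cite{KW}. Galois cohomology shows that the global deformation
ring has dimension at least one, and an automorphy lifting theorem shows that
it is finite over $\Z_p$. In dimension $n$ this gives lifts on potentially
diagonalizable components \cite{BLGGT,BG}. The argument uses Harris's trick
\cite{Har} of tensoring with an induced character. The theorem of \cite{CEG} is
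proved by tensoring with more general compatible systems. It moves a component
from one global setting to another, but cannot produce a first global setting.

More recently, Emerton, Gee, Pan and Zhu \cite{EGPZ} constructed lifts on
arbitrary components for two-dimensional representations of totally real
fields. Their method does not show that the lifts are potentially modular. They
point out that it should extend to $n=3$ by the work of Bartlett, Le Hung and
Levin \cite{BLL}. Dieulefait \cite{Die} has shown, for $n=2$ and $p\ge7$, how
to pass from potential modularity to modularity. If auxiliary ramification is
allowed, lifts exist for general reductive groups when $p$ is large \cite{FKP}.

The bound $p>2(n+1)$ serves to guarantee Thorne's adequacy condition
\cite{Tho12}. Adequacy can fail for smaller $p$; see \cite{GHT}. One such
failure, with $n=2$ and $p=5$, was overcome by Khare and Thorne \cite{KT}.

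\subsection{A sketch of the proofs}
Section~\ref{s:local} is local. We show that two de Rham representations with
conjugate monodromy operators lie on a common component, after tensoring with
suitable sums of characters and extending the base field. We regard a
representation as a modification of a bundle on the Fargues--Fontaine curve. We
first forget the Galois action, and join two modifications by families which
are built from flags of subbundles, in the spirit of Drinfeld and Simpson
\cite{DS}. By a theorem of Colmez, $\Qb$ is dense in $\BdR^+$. This allows us
to perturb each family to one defined by filtrations over a finite extension,
and so to a family of Galois representations.

Section~\ref{s:TW} removes adequacy. Taylor--Wiles primes may then fail to kill
the dual Selmer group, so the patched deformation ring need not be a power
series ring over the local one. We show that its singularities can be pushed
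into codimension two, which is enough to control its components. For this we
kill dual Selmer groups at points of characteristic $p$, an idea due to Skinner
and Wiles \cite{SW}. We use ultrafilters as in \cite{Sch,Pan}.

In Section~\ref{s:lifts}, Harris's trick and the local theorem move automorphy
between components with the same monodromy. Every monodromy type occurs on an
ordinary component, and ordinary automorphy lifting changes the type.

\subsection{Notation, conventions, and background material}
We use the terminology of \cite[\S1.5]{CEG}, except that the cyclotomic
character $\eps$ has Hodge--Tate weight $+1$. The coefficient field $E$, with
ring of integers $\cO$, uniformizer $\varpi$ and residue field $\F$, is
enlarged whenever necessary. All components are geometric components. The
\emph{Jordan type} of a de Rham representation is that of its monodromy
operator.

A \emph{problem} for $\sbar$ is a collection $\cC=(\mu,S,(C_v))$ as in
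Theorem~\ref{A}, and $R_\cC$ is its universal deformation ring. We say that
$\cC$ is \emph{automorphic} if $R_\cC$ is finite over $\cO$ and all its
$\Qb$-points are automorphic. We use the following facts.
\begin{itemize}
\item[(F1)] If $\sbar$ is acceptable then $\dim R_\cC\ge1$
\cite[Cor.~5.1.1]{BG}. So if $R_\cC$ is finite over $\cO$, it has a
$\Qb$-point.
\item[(F2)] An automorphic representation gives a regular point of the generic
fibre of each local lifting ring \cite[proof of Lem.~1.5.23]{CEG}.
\item[(F3)] There are solvable totally real Galois extensions with prescribed
Galois completions at finitely many finite places, linearly disjoint from a
given field \cite[Lem.~4.1.2]{CHT}.
\item[(F4)] Let $M$ be CM, and let $\chi$ be a de Rham character of $G_{M^+}$
which is constant on complex conjugations. Take finitely many split places of
$M^+$, including all those above $p$, and a local character (de Rham if above
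$p$) at one place over each. There is a character $\theta$ of $G_M$ with
$\theta\theta^c=\chi|_{G_M}$ which agrees with these on inertia. Its reduction
may be prescribed, compatibly with these data \cite[Lem.~A.2.5]{BLGGT}.
\end{itemize}

\section{Families of semistable representations}\label{s:local}

\subsection{Linked representations}
A \emph{path} is the affinoid algebra $R$ of the closed unit disc over $E$,
with coordinate $x$, with finitely many open discs removed, none of which
contains $0$ or $1$. A path is a principal ideal domain, and remains one after
any complete extension of scalars.

\begin{lem}\label{avoid}
Let $k_1,\dots,k_r$ be complete algebraically closed extensions of $E$ with the
same value group and residue field as $\Qb$, and let
$z_i\in k_i\setminus\{0,1\}$. After enlarging $E$, there is a path containing
no point above any $z_i$.
\end{lem}
\begin{proof}
We may suppose $|z_i|\le1$ and, by symmetry, $|z_i|\le|z_i-1|$. There is an
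algebraic $c_i\in k_i$ with $|z_i-c_i|<|z_i|$. The open disc with centre $c_i$
and radius $|c_i|$ contains $z_i$, but not $0$ or $1$. Remove these discs and
their conjugates over $E$.
\end{proof}

\begin{defn}
Being \emph{linked} is the equivalence relation on de Rham representations of
open subgroups of $G_{\Q_p}$ generated by the following. On some $G_{K'}$ the
two representations are the fibres at $0$ and $1$ of a continuous
$G_{K'}\to\GL_d(R)$, where $R$ is a path, and all fibres at closed points are
semistable with the same Hodge type and Jordan type.
\end{defn}

Isomorphic representations are linked: conjugate by $1-x+xg$. So are unramified
twists: after base change the twist sends Frobenius to some $y$ with $|y-1|<1$,
and we use $1-x+xy$.

\begin{lem}\label{strata}
Let $\mathcal X$ be the spectrum of the generic fibre of a semistable lifting
ring of fixed Hodge type. Let $\mathcal X_J$ be the locally closed subscheme on
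which the Jordan type is $J$.
\begin{enumerate}
\item $\mathcal X_J$ is regular, so its connected components are irreducible.
\item The Jordan type is constant near each regular point of $\mathcal X$.
\item Two linked representations with values in $\GL_d(\cO)$ lie, over every
sufficiently large $K'$, on one connected component of some $\mathcal X_J$ for
the trivial residual representation of $G_{K'}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $q$ be the size of the residue field of the base, and let $\mathcal N$ be
the scheme of pairs $(\Phi,N)\in\GL_d\times\gl_d$ with $N\Phi=q\Phi N$. By
\cite[Thm.~2.5.5, Lem.~3.2.1, Prop.~3.3.1]{Kis}, the completed local rings of
$\mathcal X$ at closed points agree with those of $\mathcal N$ up to formal
variables, compatibly with $N$. The stratum $\mathcal N_J$ is a torsor over a
nilpotent orbit under the centralizer, so it is smooth and irreducible of
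dimension $d^2$. This gives (1). It also shows that the closures of the strata
are the irreducible components of $\mathcal N$, which gives (2).

For (3), enlarge $K'$ until each family in the chain takes values in
$1+pM_d(R^\circ)$. It is then induced by a map from the lifting ring of the
trivial representation. As $R$ is reduced and Jacobson, the connected scheme
$\Spec R$ maps to $\mathcal X_J$.
\end{proof}

Let $C$ be the completion of $\Qb$. Let $\Sigma$ be the profinite set of
$\Q_p$-embeddings of the coefficient field $\Qb$ into $C$, with its invariant
probability measure. A \emph{weight} is a locally constant function
$\Sigma\to\Z$. A de Rham representation of $G_K$ has weights
$u_1\le\dots\le u_d$, whose values at $\tau$ are the Hodge--Tate weights
labelled by $\tau^{-1}|_K$. The aim of this section is the following result.

\begin{thm}\label{local}
Let $\rho,\rho'$ be $n$-dimensional de Rham representations of $G_K$ of the
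same Jordan type, with weights $u_i$ and $u_i'$. There is a constant $c$ with
the following property. Let $z$ be a weight with $\int z=0$ and $|z|\ge c$. Let
$\chi_i^\pm$ and $\psi_i^\pm$ be de Rham characters of weights $u_i'\pm z$ and
$u_i\pm z$. Then $\rho\otimes\bigoplus_{i,\pm}\chi_i^\pm$ and
$\rho'\otimes\bigoplus_{i,\pm}\psi_i^\pm$ are linked.
\end{thm}

\subsection{Admissible lattices}
Let $X=Y/\varphi^\Z$ be the adic Fargues--Fontaine curve attached to $C^\flat$
and $\Q_p$. Let $\infty$ be its point with completed local ring $\BdR^+$, and
let $t$ be the usual uniformizer. From now on $R$ is either $E$ or a path, and
$X_R=X\times_{\Q_p}\operatorname{Spa}R$.

We recall some facts from \cite{FF} and \cite[\S8.7]{KL}. The bundles on $X_E$
and their cohomology are those of a connected regular noetherian scheme of
dimension one. The residue fields at its closed points are untilts of
$C^\flat$, so Lemma~\ref{avoid} applies to them. Line bundles are determined by
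their degree, those of degree $\ge0$ have no $H^1$, and $H^0(X_E,\cO)=E$. The
curve $X$ is covered by two strongly noetherian affinoids \cite{Ked} with
affinoid intersection. Applying $\hot R$ to the \v Cech complex gives
\[ H^0(X_R,\cO)=R,\qquad H^1(X_R,\cO)=0. \]
In particular, an extension of trivial bundles on $X_R$ is trivial.

The points of $X_E$ above $\infty$ are indexed by the embeddings
$\tau:E\to C$. We always take $E$ so large that the weights in use depend only
on $\tau|_E$. For a weight $w$ put $\cO(w)=\cO(\sum_\tau w(\tau)\infty_\tau)$.
We normalize degrees so that $\deg\cO(w)=\int w$.

Put $B_R^+=\varprojlim_m(\BdR^+/t^m)\hot_{\Q_p}R$. This is a product indexed by
the $\tau$, so $t^w$ makes sense. Since $B_R^+/t$ is a product of principal
ideal domains, finite projective $B_R^+$-modules of constant rank are free. Let
$\cE$ be a bundle of rank $d$ on $X_R$, with completion $\widehat\cE$ along
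$\infty$, and let $w=(w_1,\dots,w_d)$ be a tuple of weights. A \emph{frame} is
a basis $a=(a_j)$ of $\widehat\cE$. A \emph{lattice of type $w$} is a module
\[ \Xi(a,w)=\bigoplus_j B_R^+\,t^{w_j}a_j\subset\widehat\cE[1/t]. \]
The type depends only on the multisets $\{w_j(\tau)\}_j$. Let $\cE(\Xi)$ be the
bundle which equals $\cE$ away from $\infty$ and has completion $\Xi$. We call
$\Xi$ \emph{admissible} if $\cE(\Xi)$ is trivial.

\begin{lem}\label{open}
Let $m\ge1$ bound all the $|w_j|$. If $\Xi(a,w)$ is admissible, then so is
$\Xi(a',w)$ for every $a'$ sufficiently close to $a$ modulo $t^{2m}$.
\end{lem}
\begin{proof}
Write $\Xi,\Xi'$ for the two lattices. Taking coordinates in the frame $a$
gives a map of Banach $R$-modules
\[ \pi_a:H^0(X_R,\cE(m\infty))\longrightarrow
\bigoplus_jt^{-m}B_R^+/t^{w_j}B_R^+. \]
Its kernel is $H^0(\cE(\Xi))\cong R^d$, and it is surjective because
$H^1(\cE(\Xi))=0$. The target has the form $W\hot_ER$ for a Banach space $W$,
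so $\pi_a$ has a continuous $R$-linear section $\iota$. For $a'$ near $a$ the
operator $\pi_{a'}\iota$ is near the identity. Then
$1-\iota(\pi_{a'}\iota)^{-1}\pi_{a'}$ carries a basis $g$ of $\ker\pi_a$ to a
nearby tuple $g'$ in $\ker\pi_{a'}=H^0(\cE(\Xi'))$.

Now $\det\cE(\Xi')=\det\cE(\Xi)$ as subsheaves of $\det(\cE(m\infty))$, and
this line bundle is trivialized by $\det g$. So $\det g'/\det g$ is an element
of $R$ close to $1$. It is therefore a unit, and $g'$ trivializes $\cE(\Xi')$.
\end{proof}

\subsection{From lattices to Galois representations}
Fix a nilpotent $N\in M_d(E)$. For $\Phi\in\GL_d(R)$ with $N\Phi=p\Phi N$, let
$\cE(\Phi)$ be the descent of $\cO_Y\hot R^d$ along $\varphi\otimes\Phi$. For
$\alpha\in E^\times$ we have $\deg\cE(\alpha)=-v_p(\alpha)$. A \emph{datum} is
a pair $(\Phi,\Xi)$ with $\Xi$ an admissible lattice in $\cE(\Phi)$. Two data
over $E$ are \emph{equivalent} if, after enlarging $E$, they are joined by a
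finite chain of data over paths.

We recall the relation with Galois representations \cite[Ch.~10]{FF}. The
operator $\exp(\log[p^\flat]N)$ identifies $\cO_Y\hot R^d$ with the kernel of
the total monodromy on $(\cO_Y\hot R^d)[\log[p^\flat]]$. This gives
$\cE(\Phi)$ an $R$-linear action of $G_{\Q_p}$, and identifies its completion
equivariantly with $(B_R^+)^d$. Call a frame \emph{algebraic} if it lies in
$\GL_d(K'\otimes_{\Q_p}R)$ for a finite $K'/\Q_p$, which we take to contain all
conjugates of $E$. Then $\Xi=\Xi(a,w)$ is $G_{K'}$-stable. If $R=E$ and $\Xi$
is admissible, then $H^0(\cE(\Phi)(\Xi))$ is a semistable representation of
$G_{K'}$. Its $(\varphi,N)$-module is $K_0'\otimes(E^d,\Phi,N)$, and its
filtration is split by placing $a_j$ in degree $-w_j$.

Every de Rham representation arises in this way on an open subgroup. Indeed, a
$(\varphi,N)$-module over $K_0\otimes E$, with $f=[K_0:\Q_p]$, is determined by
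the pair $(\varphi^f,N)$ on one factor. Choose $f$th roots of the eigenvalues
of $\varphi^f$ so that multiplying an eigenvalue by $p^f$ multiplies its root
by $p$. Take the unipotent $f$th root of the unipotent part. This gives $\Phi$
with $\Phi^f=\varphi^f$ and $N\Phi=p\Phi N$.

\begin{prop}\label{approx}
De Rham representations with equivalent data are linked.
\end{prop}
\begin{proof}
Take a chain of data over paths $R_i$. After permuting the frames at each
$\tau$, we may write the lattices as $\Xi(a_i,w)$ with a single $w$. We may also
assume that $a_i(1)=a_{i+1}(0)$. To see this, suppose that frames $b,b'$ over
$E$ define the same lattice. By Lemma~\ref{avoid}, $(1-x)b+xb'$ is a frame over
some path. Its lattice is contained in the constant one and has the same
determinant, so is constant. We insert such paths into the chain.

By Colmez's theorem \cite{Col}, $\Qb$ is dense in $\BdR^+/t^{2m}$. Hence
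$\Qb\otimes R_i$ is dense in $B_{R_i}^+/t^{2m}$. Choose algebraic frames close
to those at the nodes, leaving the algebraic frames at the two ends unchanged.
Approximate each $a_i$ by an algebraic frame, and correct it by a small linear
polynomial in $x$ so that it takes the chosen values at $0$ and $1$. By
Lemma~\ref{open} the new lattices $\Xi_i$ are admissible.

For $K'$ large, $G_{K'}$ acts on the free $R_i$-module
$V_i=H^0(\cE(\Phi_i)(\Xi_i))$. The action is continuous, because
$V_i\otimes_{R_i}(C\hot R_i)=\Xi_i/t\Xi_i$ equivariantly. The fibres of $V_i$
are semistable, with weights $w$ and monodromy $N$. Adjacent families have
isomorphic fibres at their common node.
\end{proof}

\subsection{Flags}
Two admissible lattices in a bundle $\cE$ on $X_E$ are \emph{homotopic} if,
after enlarging $E$, they are joined by a chain of admissible lattices in the
pullbacks of $\cE$ to paths. A \emph{$w$-flag} in a bundle on $X_R$ is a full
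flag of subbundles $\cF_j$ with $\cF_j/\cF_{j-1}\cong\cO(w_j)$. A lattice is
\emph{subordinate} to it if it equals $\Xi(a,w)$ for a frame $a$ adapted to the
flag.

\begin{lem}\label{flags}\leavevmode
\begin{enumerate}
\item Every $w$-flag has subordinate lattices, and they are admissible.
\item Over $E$, any two lattices subordinate to one $w$-flag are homotopic.
\item Over $E$, an admissible lattice of type $w_1\le\dots\le w_d$ is
subordinate to some $w$-flag.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Adapted frames exist, and $\cE(\Xi)$ is an iterated extension of copies of
$\cO$.

(2) Interpolate the two frames linearly and apply Lemma~\ref{avoid}.

(3) For each $\tau$, the sections of $\cE(\Xi)$ which lie in
$t^{w_1(\tau)+1}\widehat\cE_\tau$ form a proper $E$-subspace. Choose a section
outside all these subspaces. It has the form $t^{w_1}a_1$ with $a_1$ part of a
frame, and its saturation $\cF_1$ in $\cE$ is $\cO(w_1)$. The image of $\Xi$ in
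$\cE/\cF_1$ is admissible, and its elementary divisors are at least $w_1$. Apply
induction to it, and lift the resulting frame arbitrarily. Since
$t^{w_1}a_1\in\Xi\subset t^{w_1}\widehat\cE$, the lifted frame together with
$a_1$ diagonalizes $\Xi$.
\end{proof}

Suppose that $\deg\cE=\sum_j\int w_j$. An embedding of
$\bigoplus_{j<d}\cO(w_j)$ as a subbundle of $\cE$ then defines a $w$-flag, the
last graded piece being determined by $\det\cE$. The same holds over a path,
provided that $\det\cE$ is pulled back from $X_E$.

\begin{lem}\label{pencil}
Let $\sigma_0,\sigma_1:\bigoplus_{j<d}\cO(w_j)\to\cE$ be two such embeddings
over $E$. Lattices subordinate to the two flags are homotopic. In particular,
if $d=2$, any two admissible lattices of the same type are homotopic.
\end{lem}
\begin{proof}
By Lemma~\ref{flags} it suffices to find a path over which
$P(x)=\bigwedge^{d-1}((1-x)\sigma_0+x\sigma_1)$ vanishes nowhere. Work on the
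schematic curve. Let $Q(x)$ be the greatest common divisor of the coordinates
of $P$ over the function field, normalized by $Q(0)=1$.

At a closed point $y$, some $\cO_y$-linear form sends $P$ to a polynomial in
$\cO_y[x]$ with constant term $1$. This polynomial is divisible by $Q$. So the
reciprocal roots of $Q$ are integral over $\cO_y$, and $Q\in\cO_y[x]$. As $y$
is arbitrary, $Q\in E[x]$. Also $Q(1)\ne0$.

Write $Q$ as a combination of the coordinates of $P$. Away from finitely many
closed points $y$, this shows that $P$ vanishes only at roots of $Q$. At each
remaining $y$, the polynomial $P$ has finitely many zeros in $k(y)$, none equal
to $0$ or $1$. Now apply Lemma~\ref{avoid}. The last assertion follows from
Lemma~\ref{flags}(3).
\end{proof}

\begin{lem}\label{swap}
Let $\Xi$ be subordinate to a $w$-flag over $E$. Let $w'$ be obtained by
exchanging $w_j$ and $w_{j+1}$ on an open and closed subset of $\Sigma$. Suppose
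that $\int w_j'\le\min(\int w_j,\int w_{j+1})$. Then $\Xi$ is homotopic to a
lattice subordinate to a $w'$-flag.
\end{lem}
\begin{proof}
Put $\cH=\cF_{j+1}/\cF_{j-1}$. There is a nonzero map
$f:\cO(w_j')\to\cO(w_{j+1})$, and it lifts to $\cH$ because
$H^1(\cO(w_j-w_j'))=0$. Choose $f':\cO(w_j')\to\cO(w_j)$ which does not vanish
at the zeros of $f$. Adding a general multiple of $f'$ to the lift makes
$\cO(w_j')$ a subbundle of $\cH$. Use it to replace $\cF_j$; this gives a
$w'$-flag.

Write $\Xi=\Xi(a,w)$ with $a$ adapted, and identify $\widehat\cH$ with the span
of $a_j,a_{j+1}$. By Lemma~\ref{pencil}, the lattice induced on $\cH$ is
homotopic to one subordinate to the new flag of $\cH$. To each lattice in this
homotopy add the span of the $t^{w_i}a_i$ for $i\ne j,j+1$. The resulting
lattices in $\cE$ are admissible, because the modified bundles are extensions
of trivial bundles.
\end{proof}

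\subsection{Proof of the local theorem}
Say that a de Rham representation \emph{has a $w$-flag} if its lattice is
subordinate to one.

\begin{prop}\label{room}
Let $\rho_1,\rho_2$ be $d$-dimensional de Rham representations of the same
Jordan type, both having $w$-flags. Suppose that for some integer $A\ge1$,
\[ \Bigl|\int w_j\Bigr|\le A\quad(j\le d),\qquad
\int\max(w_j-w_{j+1},0)\ge41d^2A\quad(j<d). \]
Then $\rho_1$ and $\rho_2$ are linked.
\end{prop}
\begin{proof}
Choose data $(\Phi_1,\Xi_1)$ and $(\Phi_2,\Xi_2)$ for the same Jordan matrix
$N$, with the semisimple parts of $\Phi_1,\Phi_2$ diagonal. Put $M=40A$.

\emph{Step 1: changing the flags.} For $j<d$ put
$T_j=\sum_{i\le j}(M+\int w_i)$, so that $0<T_j\le41dA$. Since $E$ has
extensions of every degree, any open and closed subset of $\Sigma$ can be
divided in any rational proportion. Divide each level set of $w$ into $d$ equal
parts. Within the $j$th parts we can then choose an open and closed set $U_j$
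with $\int_{U_j}(w_j-w_{j+1})=T_j$. The $U_j$ are disjoint.

For $j=1,\dots,d-1$ in turn, exchange entries $j$ and $j+1$ on $U_j$. This
changes their integrals from $(\int w_j+T_{j-1},\int w_{j+1})$ to
$(-M,\int w_{j+1}+T_j)$, where $T_0=0$. So Lemma~\ref{swap} applies at each
stage. We arrive at a tuple $w^*$ with $\int w_j^*=-M$ for all $j<d$. In a
$w^*$-flag, the extensions forming $\cF_{d-1}$ split.

Call a datum \emph{standard} if its lattice is subordinate to the $w^*$-flag of
a subbundle embedding $\cO(-M)^{d-1}\to\cE(\Phi)$. We have shown that both our
data are equivalent to standard ones. By Lemma~\ref{pencil}, all standard data
with the same $\Phi$ are equivalent. It remains to move $\Phi$.

\emph{Step 2: the unipotent part.} Write $\Phi=\Phi_s\exp(U)$ for the Jordan
decomposition, so that $U$ commutes with $N$. Choose $b\in W(\Fb)$ with
$\varphi(b)=b-1$. Over the unit disc, $\exp(bxU)$ identifies the constant
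bundle $\cE(\Phi_s)$ with $\cE(\Phi_s\exp(xU))$. A standard datum for $\Phi$
therefore extends over this path. So we may assume that $\Phi_1,\Phi_2$ are
diagonal. Their entries have valuation in $[-A,A]$, because the bundles have
$w$-flags.

\emph{Step 3: a path of diagonal matrices.} Let the Jordan blocks have sizes
$n_i$. On the $i$th block $\Phi_1^{-1}\Phi_2$ is a scalar, which we write as
$\beta_i^d$. Put $\beta_i(x)=1-x+x\beta_i$. The conditions
$|\beta_i(x)|\ge\min(1,|\beta_i|)$ define a path $R$, on which
$|v_p(\beta_i(x))|\le2A/d$. Define $\Phi(x)$ on the $i$th block to be
\[ \Phi_1\cdot\beta_i(x)^d\prod_k\beta_k(x)^{-n_k}. \]
Its determinant is constant, and its entries $\alpha_j(x)$ have valuation in
$[-5A,5A]$. We have $\Phi(0)=\Phi_1$. Since $\cE(\Phi_1)$ and $\cE(\Phi_2)$
have equal degrees, $\Phi(1)$ is a unit scalar times $\Phi_2$. After an
unramified twist of $\rho_2$ we may assume that $\Phi(1)=\Phi_2$.

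\emph{Step 4: a subbundle over the path.} Put $b_j=p^M/\alpha_j(x)$, so that
$35A\le v_p(b_j)\le45A$. For $y\in C^\flat$ with $0<|y|<1$, the series
\[ f_j(y)=\sum_{k\in\Z}b_j^{-k}[y^{p^k}] \]
converges on $Y\times\operatorname{Spa}R$ and satisfies
$\varphi f_j(y)=b_jf_j(y)$. It is thus a map $\cO(-M)\to\cE(\alpha_j(x))$. At a
point of rank one, the valuations of its terms are strictly convex in $k$. So
it can vanish only if two consecutive terms have equal valuation, which means
that $v_p(b_j)\in(p-1)p^\Z v_p([y])$.

A common zero of $f_i(y^2)$ and $f_j(y^3)$ would therefore give
$v_p(b_j)/v_p(b_i)\in\frac32p^\Z$. This is impossible, since the ratio lies in
$[\frac79,\frac97]$. So at each point, either all the $f_j(y^2)$ or all the
$f_j(y^3)$ are nonzero. The $d\times(d-1)$ matrix with $f_j(y^2)$ in position
$(j,j)$, $f_{j+1}(y^3)$ in position $(j+1,j)$, and zeros elsewhere thus has
rank $d-1$ everywhere. It embeds $\cO(-M)^{d-1}$ as a subbundle of
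$\cE(\Phi(x))$. By Lemma~\ref{flags}(1) we obtain a datum over $R$ with
standard fibres at $0$ and $1$. Proposition~\ref{approx} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
By Lemma~\ref{flags}(3), $\rho$ has a $u$-flag and $\rho'$ has a $u'$-flag.
Let $w$ list the $d=2n^2$ weights $u_i+u_j'\pm z$, in lexicographic order of
$(i,j,\pm)$. Interleaving the flags of the direct summands gives a $w$-flag for
each of the two tensor products. Their Jordan types agree. The integrals of the
entries of $w$ do not depend on $z$. Consecutive entries differ by $\pm2z$ plus
a weight independent of $z$, and $\int\max(\pm2z,0)=\int|z|\ge c$. So
Proposition~\ref{room} applies once $c$ is large.
\end{proof}

\section{Automorphy lifting without adequacy}\label{s:TW}

\subsection{Taylor--Wiles places}
Call $\sbar$ \emph{Lie-adequate} if it is acceptable and the semisimple
elements of $H=\sbar(G_{F(\zeta_p)})$ generate $\gl_n$ as a Lie algebra. It is
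equivalent to ask that their eigenprojections generate $\gl_n$. In this section
$\sbar$ is Lie-adequate, $\mu$ is fixed, and the places of $S$ split in $F$.
Let $\Rl$ be the completed tensor product of the unrestricted lifting rings at
the places of $S$.

A \emph{Taylor--Wiles place} is a place $q\notin S$ of $F^+$, split in $F$ and
with $\mathbf Nq\equiv1\bmod p$, together with a decomposition group and an
idempotent $\eb_q\in M_n(\F)$. We require either that $\sbar(\mathrm{Frob}_q)$
is semisimple and $\eb_q$ is one of its eigenprojections, or that $\eb_q=1$.
For a lift of $\sbar$, let $e_q$ be the spectral idempotent of Frobenius which
lifts $\eb_q$. We allow the tame lifts in which a generator $\tau_q$ of tame
inertia acts as $1+(z_q-1)e_q$ for a scalar $z_q$. For places of the first kind
this is the condition of \cite[\S4]{Tho12}.

For a finite set $Q$ of such places, let $R_Q^\square$ be the resulting global
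deformation ring, framed at $S$. Put $\Rb_Q=R_Q^\square/\m_{\Rl}$ and
$g_Q=\#Q-[F^+:\Q]n(n-1)/2$.

\begin{prop}\label{TW}
There are sets $Q_N$ of Taylor--Wiles places with $\mathbf Nq\equiv1\bmod p^N$
and with $g=g_{Q_N}$ independent of $N$, a complete noetherian local
$\Rl$-algebra $R_\infty$, and surjections of $\Rl$-algebras
$R_\infty\to R_{Q_N}^\square/\m^N$, with the following property. Let $B$ be any
complete noetherian local $\Rl$-algebra with residue field $\F$. Then the
preimage in $\Spec(R_\infty\hot_{\Rl}B)$ of each irreducible closed
$Z\subset\Spec B$ is irreducible, of dimension $\dim Z+g$.
\end{prop}

We begin with the usual computation. Let $A=\F'[[t]]$ with $\F'/\F$ finite; in
this section $t$ is a formal variable. Let $r$ be the representation given by a
point $\Rb_Q\to A/t^m$. At $q\in Q$, the off-diagonal blocks of $\ad r$ with
respect to $e_q$ have no cohomology, and the diagonal blocks are unramified.
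The local condition is the direct sum of the unramified classes and a free
module of rank one, generated by $e_q$ times a ramified additive character.

Accordingly, the dual Selmer group
$\Sel_Q^\perp(r)\subset H^1(G_{F^+,S\cup Q},\ad r(1))$ consists of the classes
$\psi$ which at each $q\in Q$ are unramified and satisfy
$\tr(e_q\psi(\mathrm{Frob}_q))=0$. There is no condition at $S$. Since $\sbar$
is acceptable, $\ad r$ and $\ad r(1)$ have no $G_{F^+}$-invariants. The
Greenberg--Wiles formula gives, as in \cite[Lem.~2.3.4]{CHT},
\begin{equation}\label{GW}
\len_A\operatorname{Der}_\F(\Rb_Q,A/t^m)=mg_Q+\len_A\Sel_Q^\perp(r).
\end{equation}

\subsection{The singular locus}
Fix a nonprincipal ultrafilter on the positive integers. Limits in $N$ and the
words ``almost all'' refer to it. A \emph{system} $Q$ is a finite set of
sequences $q=(q_N)$ of Taylor--Wiles places, distinct for each $N$, such that
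$\mathbf Nq_N\to1$ in $\Z_p$. Write $Q_N$ for the set of $N$th terms. The rings
$R_{Q_N}^\square$ have boundedly many generators by \eqref{GW}. So the
ultraproduct of the rings $R_{Q_N}^\square/\m^m$ is finite, and is isomorphic
to almost all of them. Let $R_Q^\square$ be the inverse limit over $m$ of these
ultraproducts, and define $\Rb_Q$ and $g_Q$ as before. If $Q\subset Q'$, then
$\Rb_Q$ is the quotient of $\Rb_{Q'}$ by the $z_q-1$ for $q\in Q'\setminus Q$.

Let $\delta_Q$ be the dimension of $\Sel^\perp_{Q_N}(\rhobar)$ for almost all
$N$. Then $\delta_Q\le\delta_\emptyset$.

\begin{lem}\label{pres}
We have
$\Rb_Q\cong\F[[x_1,\dots,x_{g_Q+\delta_Q}]]/(f_1,\dots,f_{\delta_Q})$.
\end{lem}
\begin{proof}
The number of generators is given by \eqref{GW}. Let $J$ be the ideal of
relations, and fix $m\ge2$. Modulo $\varpi$, the local lifting ring at $q_N$ is
a power series ring modulo $(z_q-1)^{p^a}$, where $p^a\to\infty$ with $N$. So
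for almost all $N$ the local conditions are unobstructed on Artinian
$\F$-algebras with $\m^m=0$. The usual obstruction argument
\cite[\S\S2.2--2.3]{CHT}, restricted to these algebras, bounds the dimension of
$(J+\m^m)/(\m J+\m^m)$ by $\delta_Q$. For large $m$ this space is $J/\m J$, by
the Artin--Rees lemma.
\end{proof}

Let $Z_Q\subset\Spec\Rb_Q$ be the closed set on which
$(\partial f_i/\partial x_j)$ has rank less than $\delta_Q$. Let $\mathfrak p$
be a one-dimensional prime of $\Rb_Q$. Let $A=\F'[[t]]$ be the normalization of
$\Rb_Q/\mathfrak p$, with fraction field $k$. Call $\mathfrak p$ \emph{good} if
the $\eb_q$ for which $z_q\ne1$ in $A$ generate $\gl_n$ as a Lie algebra.

\begin{lem}\label{key}
If $\mathfrak p\notin Z_Q$, then $\mathfrak p\notin Z_{Q'}$ for all
$Q'\supset Q$. If $\mathfrak p$ is good, then $\mathfrak p\notin Z_{Q'}$ for
some $Q'\supset Q$.
\end{lem}
\begin{proof}
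\emph{Step 1: reduction to a statement about cocycles.} For each $m$ and almost
all $N$, the prime $\mathfrak p$ gives a representation $r_{N,m}$ over $A/t^m$;
we use the basis supplied by one of the framings. Their limit is a homomorphism
$r:\Gamma\to\cG_n(A)$, where $\Gamma$ is the ultrapower of $G_{F^+}$. Let $D_m$
be the ultraproduct of the groups $\Sel_{Q_N}^\perp(r_{N,m})$.

By \eqref{GW}, $\len D_m=mh+O(1)$, where $h$ is $\delta_Q$ minus the rank of
the Jacobian matrix at $\mathfrak p$. The vanishing of $H^0$ and the
description of the local conditions give $D_m\cong D_{m'}[t^m]$ for $m'\ge m$.
Hence $T_Q=\varprojlim D_m$ is free of rank $h$ over $A$. Thus
$\mathfrak p\in Z_Q$ if and only if $T_Q\ne0$. Moreover $T_{Q'}$ is the
submodule of $T_Q$ cut out by the linear forms
$\tr(e_q\psi(\mathrm{Frob}_q))$ for $q\in Q'\setminus Q$. This proves the first
assertion.

Suppose that $\mathfrak p$ is good and $T_Q\ne0$. It suffices to lower the rank
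of $T_Q$. Take a primitive element, and represent it by compatible cocycles
$\psi_{N,m}$. Their limit is a cocycle $\psi:\Gamma\to\ad r(1)$ which is not a
coboundary modulo $t$. Since $\ad\rhobar(1)$ has no invariants, $\psi$ is not a
coboundary over $k$ either.

Let $\Gamma_0\subset\Gamma$ be the common kernel of the limits of $\eps$ and of
the quadratic character $\delta_{F/F^+}$. A \emph{test pair} $(\gamma,\eb)$
consists of $\gamma\in\Gamma_0$ and an idempotent, where either
$\sbar(\gamma)$ is semisimple with eigenprojection $\eb$, or $\eb=1$. Let $e$
be the corresponding spectral idempotent of $r(\gamma)$. We claim that
\[ \tr(e\,\psi(\gamma))\ne0\quad\text{for some test pair.} \]
Granting this, the trace is nonzero modulo some $t^m$. By Chebotarev's theorem,
choose $q_N$ whose Frobenius agrees with $\gamma_N$ on $F(\zeta_{p^N})$ and on
the fields cut out by $r_{N,m}$ and $\psi_{N,m}$. Adding $(q_N)$ to $Q$ lowers
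the rank.

\emph{Step 2: an isotropic Lie algebra.} Suppose that the claim fails. Let
$\eta^2=0$, and consider the representation
$\widetilde r=(1+\eta\psi)r:\Gamma_0\to\GL_n(A[\eta])$. Write $\widetilde e$
for its spectral idempotents. When a matrix is multiplied by $1+uX$, the
logarithmic derivative at $u=0$ of its determinant on a spectral summand with
idempotent $e$ is $\tr(eX)$. So our assumption says that
$\det(\widetilde r(\gamma)\mid\operatorname{im}\widetilde e)\in A$ for every
test pair.

Let $\mathcal I$ be the set of $\widetilde r(\Gamma_0)$-conjugates of the
$\widetilde e_q$ with $q\in Q$ and $z_q\ne1$. Each of them comes from a test
pair. Since $\psi$ is unramified at $Q$, each $f\in\mathcal I$ satisfies
\[ \widetilde r(\tau)=1+(z-1)f \]
for some $\tau\in\Gamma_0$ and some $z\in1+tA$ with $z\ne1$. For a test pair
$(\gamma,\eb)$, let $P(u)\in A[\eta][[u]]$ be the determinant of
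$\widetilde r(\gamma)(1+uf)$ on its spectral summand lifting $\eb$. Every
$(\gamma\tau^j,\eb)$ is a test pair. So the coefficient of $\eta$ in $P$
vanishes at the infinitely many points $u=z^j-1$, and is zero by Weierstrass
preparation. Therefore $\tr(\widetilde ef)=P'(0)/P(0)$ lies in $A$.

Let $\h\subset M_n(k[\eta])$ be the $k$-span of $\mathcal I$. We have shown that
$\tr(XY)\in k$ for all $X,Y\in\h$. The space $\h$ is stable under $\Gamma_0$.
As $z,1,z^{-1}$ are distinct, $\ad f$ is a polynomial over $k$ in
$\operatorname{Ad}\widetilde r(\tau)$. So $\h$ is a Lie algebra. It surjects
onto $\gl_n(k)$ because $\mathfrak p$ is good. The trace condition then forces
$\h\cap\eta M_n(k)=0$. Thus $\h=\{X+\eta\,\partial X\}$ for a derivation
$\partial$ of $\gl_n(k)$.

\emph{Step 3: a contradiction.} Since $p$ is odd, the roots are distinct
nonzero linear forms on the diagonal subalgebra. After subtracting an inner
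derivation, $\partial$ therefore preserves that subalgebra. Applying $\partial$
to $[X,E_{ij}]$ for diagonal $X$ shows that $\partial X$ is scalar and that
$\partial E_{ij}=c_{ij}E_{ij}$ for $i\ne j$. The remaining brackets give
$c_{ij}+c_{ji}=0$ and $c_{ij}+c_{jl}=c_{il}$. So $\partial$ agrees on $\fsl_n$
with an inner derivation of $\gl_n$.

After changing $\psi$ by a coboundary over $k$, which does not affect the
traces in the claim, we have $[\h,\h]=\fsl_n(k)$. This is stable under
$\Gamma_0$, so $\psi|_{\Gamma_0}$ is a scalar-valued homomorphism
$\lambda:\Gamma_0\to k$. If $p\nmid n$, the test pairs with $\eb=1$ give
$\lambda=0$.

If $p\mid n$, then $H$ has no quotient of order $p$, so $\sbar(\Gamma_0)=H$.
Since $H$ spans $M_n$, it has an element of nonzero trace. The semisimple part
of this element has an eigenspace of dimension prime to $p$. So $\lambda$
vanishes on a whole fibre of $\Gamma_0\to H$. It therefore factors through $H$,
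and is again zero.

Thus $\psi$ is inflated from the abelian group $\Gamma/\Gamma_0$, and has
scalar values. This group acts on the scalars through
$\delta_{F/F^+}\overline\eps$, which is nontrivial because $\zeta_p\notin F$.
Hence $\psi$ is a coboundary, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{TW}]
Choose eigenprojections $\eb_1,\dots,\eb_b$ of semisimple elements of $H$ which
generate $\gl_n$. These elements have order prime to $p$, so they lie in
$\sbar(G_{F(\zeta_{p^\infty})})$. By Chebotarev's theorem there is a system
$Q=\coprod_iQ^i$ in which $Q^i$ has $\delta_\emptyset+2$ members, each with
idempotent $\eb_i$. A one-dimensional prime of $\Rb_Q$ which is not good lies in
some $\Spec\Rb_{Q\setminus Q^i}$. By Lemma~\ref{pres}, these closed sets have
dimension at most $g_Q-2$.

Choose $Q'\supset Q$ such that the intersection of $Z_{Q'}$ with the punctured
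spectrum of $\Rb_Q$ is minimal. The punctured spectrum is Jacobson, and its
closed points are the one-dimensional primes. By Lemma~\ref{key}, the
intersection contains no good prime. So
$\dim(Z_{Q'}\cap\Spec\Rb_Q)\le g_Q-2$. As $\Spec\Rb_Q$ is cut out by
$\#(Q'\setminus Q)$ equations, we get $\dim Z_{Q'}\le g-2$, where $g=g_{Q'}$.

Every component of $\Spec\Rb_{Q'}$ has dimension at least $g$. It therefore
meets the complement of $Z_{Q'}$, and has dimension exactly $g$. So the
relations $f_i$ for $\Rb_{Q'}$ form a regular sequence. Lift the presentation
to a surjection $\Rl[[x]]\to R_{Q'}^\square$, lift the $f_i$ to its kernel, and
put $R_\infty=\Rl[[x]]/(f_i)$. A suitable subsequence of the $Q_N'$ gives the
required sets and surjections.

Finally, let $D$ be the normalization of the coordinate ring of $Z$. It is a
complete local domain, finite over $B$. It suffices to show that the local ring
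$D'=D[[x]]/(f_i)$ is normal of dimension $\dim D+g$. The map $D\to D[[x]]$ is
regular, and the $f_i$ form a regular sequence on its closed fibre. So $D'$ is
flat over $D$ with Cohen--Macaulay fibres. It therefore satisfies $(S_2)$, and
it is equidimensional of dimension $\dim D+g$. The locus where the Jacobian
matrix drops rank has dimension at most $\dim D+g-2$. Outside it the fibres of
$D\to D'$ are regular. So $D'$ also satisfies $(R_1)$.
\end{proof}

\subsection{Automorphy lifting}
\begin{thm}\label{ALT}
Let $\sbar$ be Lie-adequate, and let $\cC=(\mu,S,(C_v))$ be a problem in which
all places of $S$ split in $F$. Let $r$ be an automorphic lift of $\sbar$ with
multiplier $\mu$, unramified outside $S$. Then $\cC$ is automorphic in each of
the following cases.
\begin{enumerate}
\item $r$ lies on $C_v$ for every $v\in S$.
\item At every $v\mid p$, both $r$ and $C_v$ are semistable and ordinary.
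\end{enumerate}
\end{thm}
\begin{proof}
For adequate $H$, case (1) is \cite[Thm.~1.5.26]{CEG}, which rests on
\cite[Thm.~7.1]{Cal} and \cite[\S6]{Tho12}. Case (2) is
\cite[Thms.~9.1, 10.2]{Tho12}, which rests on \cite[\S8]{Tho12}. (The
automorphic representation giving $r$ is then $\iota$-ordinary, by
local-global compatibility at $p$ and \cite[Lem.~2.5]{CT}.) Apart from
irreducibility, these proofs use adequacy only to choose Taylor--Wiles places,
in \cite[Prop.~4.4]{Tho12}. Compare \cite[\S7]{Tho17}, where replacing that
proposition allows $p\mid n$. We replace it by Proposition~\ref{TW}, as follows.

After a solvable base change preserving $H$, the cited proofs provide the
following objects. There is a ring $\Lambda$, which is $\cO$ or an Iwasawa
algebra. There is an equidimensional $\Lambda$-algebra $B$, the completed
tensor product of the relevant local lifting rings. For each $Q$ there is a
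module $M_Q$ over $R_Q^\square\hot_{\Rl}B$, built from automorphic forms on a
definite unitary group. It is finite free over the power series ring in the
framing variables over $\Lambda[\Delta_Q]$, and its $\Delta_Q$-coinvariants are
$M_\emptyset$. Here $\Delta_Q=\prod_q\Delta_q$, and $\Delta_q$ is the $p$-part
of the multiplicative group of the residue field at $q$.

At a place with $\eb_q=1$, we take as level the kernel of
$\det:\GL_n(\cO_{F_q^+})\to\Delta_q$. No Hecke projection is needed there.
Freeness and the description of the coinvariants hold because the level is
sufficiently small. The local components which occur are twists of unramified
representations, so inertia acts through the diamond character, as required.

Each stage of the patching construction uses only quotients of the $M_{Q_N}$
whose length is independent of $N$. These are killed by $\m^N$ for large $N$.
So we may patch over $R_\infty\hot_{\Rl}B$ in place of $B[[x_1,\dots,x_g]]$. We
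obtain a finite module $M_\infty$ of depth $\dim B+g$ whose coinvariants are
$M_\emptyset$. By Proposition~\ref{TW}, its support is the preimage of a union
of irreducible components of $\Spec B$.

This is exactly the conclusion drawn from patching in the cited proofs. Their
remaining arguments identify which components of $\Spec B$ occur, and are
unchanged. In (1), the unique component through $r$ occurs. In (2), one
compares two choices of $B$ and $M_Q$ which agree modulo $\varpi$; we use the
same $Q_N$ and $R_\infty$ for both.
\end{proof}

\section{Building lifts}\label{s:lifts}

\subsection{Induced representations}
We use three operations on polarized representations: restriction to a CM
extension, twisting by a de Rham character as in (F4), and induction along a
solvable Galois CM extension \cite[\S1.1]{BLGGT}. In particular we use
$s\mapsto s\otimes\Ind\theta=\Ind(s|_{G_M}\otimes\theta)$. Base changes are
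always chosen linearly disjoint from the field generated by $\zeta_p$ and the
splitting fields of the residual representations in use.

\begin{lem}\label{descent}
Let $\cC$ be a problem for $\sbar$, and let $s\mapsto s'$ be a composite of
these operations with $\sbar'$ irreducible. Let $\cC'$ be an automorphic
problem for $\sbar'$ whose components contain the images of those of $\cC$.
Then $R_\cC$ is finite over $\cO$. If the restrictions are along solvable
Galois extensions, then $\cC$ is automorphic.
\end{lem}
\begin{proof}
We argue as in \cite[Lem.~1.2.3]{BLGGT}. There is a map $R_{\cC'}\to R_\cC$.
Let $\mathfrak p$ be a prime of $R_\cC$ above the maximal ideal of $R_{\cC'}$.
Modulo $\mathfrak p$ the universal $s'$ has finite image, and hence so does
$s$. The characteristic polynomials of $s$ therefore have coefficients in $\F$.
These coefficients topologically generate $R_\cC/\mathfrak p$
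\cite[Lem.~2.1.12]{CHT}, so $\mathfrak p$ is maximal. Finiteness follows from
Nakayama's lemma. Automorphy descends through the three operations by
\cite[Lems.~2.2.1, 2.2.2, 2.2.4]{BLGGT}.
\end{proof}

Let $\sbar$ be acceptable. By class field theory, $F^+$ has a totally real
Galois extension $M^+$ with dihedral group $D$ of order $2n$, linearly disjoint
from any given field. We take it disjoint from
$\overline F{}^{\ker\sbar}(\zeta_p)$, and put $M=M^+F$. After a solvable base
change, (F3) allows us to assume:
\begin{itemize}
\item[$(*)$] the places of $S$ split completely in $M$, and $[F_v^+:\Q_p]$ is
even for $v\mid p$.
\end{itemize}
We then fix a place of $F$ above each $v\in S$, and work at that place. Choose
a place $y\nmid2$ of $F$, not above $S$, whose restriction to $F^+$ splits
completely in $M$. Call a de Rham character $\theta$ of $G_M$ \emph{suitable}
if $\theta\theta^c=1$, and its restriction to inertia has order two at one
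place above $y$ and is trivial at the others. By (F4), there are suitable
characters with any given weights above the chosen places over $p$. The
representation $s\otimes\Ind\theta$ is polarized, with the same multiplier as
$s$.

\begin{lem}\label{tensor}
If $\theta$ is suitable, then $\sbar\otimes\Ind\overline\theta$ is
Lie-adequate.
\end{lem}
\begin{proof}
Write $V\otimes W$ for this representation, and $H=\sbar(G_{F(\zeta_p)})$. The
semisimple elements of $H$ generate a normal subgroup of $p$-power index. This
subgroup is irreducible: it is $H$ if $p\mid n$, and Clifford theory applies if
$p\nmid n$. So these elements generate $\End V$ as an algebra. One of them has
nonzero trace.

The group $G_{F(\zeta_p)}$ surjects onto $H\times D$. The conjugates of inertia
at $y$ act trivially on $V$, and generate all diagonal sign matrices on $W$.
Let $g\in H$ be semisimple, and let $\sigma\in D$ satisfy $\sigma^2=1$. Every
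element above $(g,\sigma)$ acts semisimply on $V\otimes W$. The span of these
elements contains $g\otimes E_{\sigma i,i}$ for every $i\in D$.

Now $D$ is generated by involutions, and
$[a\otimes E_{ij},b\otimes E_{jl}]=ab\otimes E_{il}$ for distinct $i,j,l$. So
the Lie algebra generated by the semisimple elements contains
$\End V\otimes E_{ij}$ for all $i\ne j$, and hence contains
$\fsl(V\otimes W)$. It also contains an element $g\otimes E_{ii}$ of nonzero
trace. In particular $V\otimes W$ is irreducible over $F(\zeta_p)$.

Finally, the image of $\ker(\sbar|_{G_{F(\zeta_p)}})$ is an extension of $D$ by
a group of order prime to $p$. So any quotient of order $p$ of the image of
$G_{F(\zeta_p)}$ is a quotient of $H$. This gives the last condition of
acceptability, since $p\mid2n^2$ only if $p\mid n$.
\end{proof}

\subsection{Changing components}
\begin{prop}\label{transfer}
Let $\sbar$ be acceptable, and let $\cC=(\mu,S,(C_v))$ be a problem satisfying
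$(*)$. Let $r$ be an automorphic lift of $\sbar$ with multiplier $\mu$,
unramified outside $S$ and lying on $C_v$ for $v\nmid p$. For $v\mid p$,
suppose that $r$ and $C_v$ are semistable, that the Jordan type of $r$ is the
generic one on $C_v$, and that $C_v\otimes r$ has regular weights. Then $\cC$
is automorphic.
\end{prop}
\begin{proof}
For $v\mid p$, let $C_v^\circ\subset C_v$ be the open set on which the Jordan
type is the generic one, and choose a point $\rho_v\in C_v^\circ$. Let $u_i$
and $u_i'$ be the weights of $\rho_v$ and of $r$ at $v$. Let $z$ take each of
the values $\pm c$ on half of the embeddings of $F_v^+$, with $c$ large.

Choose suitable characters $\theta$ and $\theta'$ whose weights at the $2n$
places above $v$ are $u_i'\pm z$ and $u_i\pm z$ respectively. Multiplying
$\theta$ by a Teichm\"uller character, we may assume that
$\overline\theta=\overline\theta{}'$. Put $r'=r\otimes\Ind\theta'$. Its
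reduction is Lie-adequate and its weights are regular. It is automorphic, by
solvable base change and automorphic induction as in
\cite[proof of Prop.~4.1.1]{BLGGT}. By Theorem~\ref{local}, $r'$ is linked at
$v$ to $\rho_v\otimes\Ind\theta$.

Choose a solvable CM extension $L/F$ over which $\Ind\theta$ and $\Ind\theta'$
are unramified away from $p$, and whose completions above $p$ are large enough
for Lemma~\ref{strata}(3). By (F2), $r'|_{G_L}$ lies on a unique component
$C_w'$ at each place $w$ above $S$. The resulting problem $\cC'$ is automorphic
by Theorem~\ref{ALT}(1). By Lemma~\ref{descent}, it suffices to show that
$C_v\otimes\Ind\theta$ restricts into $C_w'$ whenever $w\mid v$.

Suppose that $v\mid p$. The image of $C_v^\circ$ is connected and has constant
Jordan type. By Lemma~\ref{strata}(3), it lies in the same connected component
of a stratum as $r'$. That connected component is irreducible, so it is
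contained in $C_w'$.

Suppose that $v\nmid p$. At $w$, the two induced representations are sums of
unramified characters with the same reductions. Tensor $C_v$ with the direct
sum of the universal unramified lifts of these reductions. This irreducible
family contains both $r'$ and the image of $C_v$, so it lies in $C_w'$.
\end{proof}

\begin{thm}\label{auto}
If $(\sbar,\mubar)$ is acceptable and automorphic, then every problem $\cC$ for
$\sbar$ is automorphic.
\end{thm}
\begin{proof}
Let $r$ be an automorphic lift. By Lemma~\ref{descent} we may make solvable
base changes. We may also enlarge $S$, using unramified components. By (F4) we
may twist $r$ so that it has multiplier $\mu$. Tensor with $\Ind\theta$ for a
suitable $\theta$ with widely spaced weights. By Lemmas~\ref{descent}
and~\ref{tensor}, this reduces us to the case that $\sbar$ is Lie-adequate. We
continue to write $n$ for its dimension.

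For $\kappa\ge1$, let $V_\kappa$ be a two-dimensional semistable,
non-crystalline representation of $G_{\Q_p}$ with weights $0,\kappa$. Such
representations exist for every $\kappa$, and $V_1$ is ordinary. For a
partition $J=(n_1,n_2,\dots)$ of $n$, put
\[ \rho_{J,\kappa}=\bigoplus_i\operatorname{Sym}^{n_i-1}V_\kappa\otimes
\eps^{2n\kappa i}. \]
It has Jordan type $J$, and its weights are distinct multiples of $\kappa$.
Frobenius slopes in different summands differ by more than $1$. Its
Weil--Deligne representation is therefore generic, so it is a regular point of
the semistable lifting ring \cite[Thm.~D]{All}. By Lemma~\ref{strata}(2), the
unique component $C_{J,\kappa}$ through it has generic Jordan type $J$. The
representation $\rho_{J,1}$ is ordinary, and hence so is the component
$C_{J,1}$ \cite[\S3.3]{Ger}.

Fix $k>2n^2$ which exceeds all differences between weights of $r$, and between
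weights of the $C_v$. After a further solvable base change we may assume $(*)$,
that $r$ and the $C_v$ are semistable above $p$, and that $\sbar$ and the
reductions of all the $\rho_{J,1}$ and $\rho_{J,k}$ are trivial there.

We claim the following. Let $\cD,\cD'$ be problems which agree away from $p$.
Suppose that above $p$ they are semistable, have the same generic Jordan types
$J_v$, and have all differences of weights less than $k$. If $\cD$ has an
automorphic point, then $\cD'$ is automorphic.

Indeed, the automorphic point has Jordan types $J_v$, by (F2) and
Lemma~\ref{strata}(2). Let $\cD''$ be obtained by using $C_{J_v,k}$ at each
$v\mid p$. By the choice of $k$, its tensor products with $\cD$ and with $\cD'$
have regular weights. Proposition~\ref{transfer} shows that $\cD''$ is
automorphic. It has a point by (F1), and a second application of the
proposition proves the claim.

Apply the claim with $\cD$ the problem on which $r$ lies, and with $\cD'$ using
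components $C_{J,1}$ above $p$. By (F1), $\sbar$ has an ordinary automorphic
lift. Now let $\cC_1$ be obtained from $\cC$ by replacing $C_v$, for $v\mid p$,
with the $C_{J,1}$ of the same generic Jordan type. By Theorem~\ref{ALT}(2) and
(F1), $\cC_1$ has an automorphic point. The claim then shows that $\cC$ is
automorphic.
\end{proof}

\subsection{The main theorems}
\begin{prop}\label{potential}
Under the hypotheses of Theorem~\ref{A}, let $F'/F$ be a finite extension.
There is a Galois CM extension $L/F$, linearly disjoint from $F'$, such that
every problem for $\sbar|_{G_L}$ with multiplier $\mu|_{G_{L^+}}$ and with the
weights of the $C_v$ is automorphic.
\end{prop}
\begin{proof}
Enlarge $F'$ so that it is Galois over $F^+$ and contains
$\overline F{}^{\ker\sbar}(\zeta_p)$. If $(\sbar,\mubar)$ is automorphic, take
$L=F$. If $p>2(n+1)$, then \cite[Prop.~3.3.1]{BLGGT} gives a Galois CM
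extension $L/F$, linearly disjoint from $F'$, over which it is automorphic. In
both cases Theorem~\ref{auto} applies.

It remains to treat the case $F\not\subset F^+(\zeta_p)$, for which we adapt
the proof of that proposition. Choose a totally real Galois extension
$K^+/F^+$, disjoint from $F'$, whose places above $p$ split in $K=K^+F$. By
(F4), choose a character $\psi$ of $G_K$ with
$\psi\psi^c=\mu^{-1}\eps^{1-2n}$. We require its weights at conjugate
embeddings to be far apart. We also require it to have order $4$ on inertia at
some split place $y$ not above $S$.

The representation
$\overline I=\Ind_{G_K}^{G_{K^+}}(\sbar\otimes\overline\psi)$ is symplectic
with multiplier $\overline\eps^{1-2n}$ \cite[\S1.1]{BLGGT}. Its two
constituents over $K(\zeta_p)$ are distinguished by inertia at $y$. They are
exchanged by $G_{K^+(\zeta_p)}$, because $K\not\subset K^+(\zeta_p)$. So
$\overline I$ is irreducible over $K^+(\zeta_p)$.

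By \cite[Thm.~3.1.2]{BLGGT}, for odd $p$, any symplectic representation with
this multiplier becomes automorphic over a totally real field $L^+$. There is
no hypothesis on its image. We may take $L^+$ to be Galois over $F^+$ and
linearly disjoint over $K^+$ from any given field. Put $L=L^+F$. Choose another
CM quadratic extension $L_1/L^+$, disjoint from the field generated by
$\zeta_p$ and the splitting field of $\overline I$.

Then $\overline I|_{G_{L_1}}$ is automorphic. It is also acceptable: its image
over $L_1(\zeta_p)$ has a subgroup of index two which is an extension of the
projective image of $\sbar|_{G_{F(\zeta_p)}}$ by a group of order prime to $p$.
The operation $s\mapsto\Ind_{G_{LL_1}}^{G_{L_1}}(s\otimes\psi)$ takes
$\sbar|_{G_L}$ to $\overline I|_{G_{L_1}}$. It preserves regularity, by the
choice of $\psi$. Now apply Theorem~\ref{auto} and Lemma~\ref{descent}.
\end{proof}

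\begin{proof}[Proof of Theorem~\ref{A}]
Let $\cC=(\mu,S,(C_v))$. Part (3) is Theorem~\ref{auto}. By
Proposition~\ref{potential} and Lemma~\ref{descent}, $R_\cC$ is finite over
$\cO$. Moreover each of its points $s$ becomes automorphic over a Galois CM
extension $L/F$, which may be chosen disjoint from any given field. By (F1),
there is such a point.

Take $L$ disjoint from the field cut out by the component group of the Zariski
closure of $s(G_F)$. The Brauer induction argument in the proof of
\cite[Thm.~5.5.1]{BLGGT} then places $(s,\mu)$ in an odd, regular, polarized
compatible system; see also \cite[proof of Lem.~4.1.8]{CEG}. This system is
potentially automorphic, and hence weakly irreducible
\cite[Lem.~1.5.11]{CEG}. This proves (2).

It remains to count the points. A tangent vector to $R_\cC[1/p]$ at $s$ is an
adjoint cohomology class which is de Rham above $p$. Restriction to $L^+$ is
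injective on such classes. By genericity, the restricted class lies in the
adjoint Bloch--Kato Selmer group \cite[\S1]{All}. This group vanishes for every
polarized automorphic representation which is irreducible over
$L(\zeta_{p^\infty})$ \cite{Tho22}. That condition holds here, by the first
paragraph of the proof of Lemma~\ref{tensor}. So the number of points is
$\dim_ER_\cC[1/p]$.

The proof of (F1) in \cite[\S4.2]{BG} gives $R_\cC=B/(f_1,\dots,f_j)$ with
$j\le\dim B-1$. Here $B$ is a power series ring over the completed tensor
product of the reduced $\cO$-flat rings defined by the $C_v$. By finiteness,
$(\varpi,f_1,\dots,f_j)$ is a system of parameters. The associativity formula
for multiplicities now gives
\[ \prod_ve(C_v)=e(B/\varpi)\le e(f;B/\varpi)
=\sum_{\mathfrak p}[k(\mathfrak p):E]\,e(f;B_{\mathfrak p})
\le\dim_ER_\cC[1/p], \]
where $\mathfrak p$ runs over the points of $\Spec R_\cC[1/p]$.
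\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Regularity is necessary by definition. The condition on $\mu_K$ is necessary
because every de Rham character of a totally real field has that form.

Conversely, suppose that both conditions hold. The construction in the proof of
\cite[Cor.~4.2.13]{CEG} does not use the parity of $n$. It gives a CM field $F$
with $F_v^+\cong K$ for all $v\mid p$, a reasonable residual representation,
and a de Rham multiplier, which restrict to the given local data at these
places. After a solvable base change split above $p$, the prolongation and the
multiplier are unramified away from $p$. Apply Theorem~\ref{A}, with $S$ the
set of places above $p$ and with $C_v=C$.
\end{proof}

\end{document}
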